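\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\GL}{GL}

\title[Fundamental groups of $K$-trivial varieties]{Non-uniruled varieties with trivial canonical class have virtually abelian fundamental group}
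\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p>0$ which has numerically trivial canonical class and is not uniruled. We show that the \'etale fundamental group of $X$ is virtually abelian. It follows that a finite cover of $X$ is the product of an abelian variety and a simply connected variety. No ordinarity or liftability is assumed, and $p$ and $\dim X$ are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

{\scshape The base field $k$ is algebraically closed of characteristic $p>0$.}
Let $X$ be a smooth projective variety with $K_X\equiv 0$. Over $\mathbb C$, an \'etale cover of such a variety is the product of an abelian variety and a simply connected variety \cite{Be}. In particular its fundamental group is virtually abelian. The proof rests on Yau's Ricci-flat metric, and in characteristic $p$ virtual abelianity is a conjecture \cite[\S1.3]{PZ26}. We compare the following conditions:
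\begin{enumerate}[leftmargin=60pt]
\item[(w-ord)] $K_X\sim0$, and Frobenius is bijective on $H^{\dim X}(X,\cO_X)$,
\item[(q-split)] $K_X\sim0$, and $X$ is quasi-$F^\infty$-split,
\item[(n-unirul)] $X$ is not uniruled,
\item[(virt-ab)] the \'etale fundamental group $\pi_1(X)$ has an abelian open subgroup.
\end{enumerate}
Patakfalvi and Zdanowicz \cite{PZ21} proved that (w-ord) implies (n-unirul), and Baudin \cite{Bau} extended this to (q-split). Our main result is the last arrow in
\[
\text{(w-ord)}\Longrightarrow\text{(q-split)}\Longrightarrow\text{(n-unirul)}\Longrightarrow\text{(virt-ab)}.
\]

\begin{theorem}\label{thm:main}
{\scshape Fundamental group:} Let $X$ be a smooth projective variety over $k$ with $K_X\equiv0$ which is not uniruled. Then $X$ has a finite \'etale cover $X'$ whose Albanese morphism induces an isomorphism $\pi_1(X')\simeq\pi_1(\Alb X')$.

In particular $\pi_1(X)$ is virtually abelian, and it is finite if all finite \'etale covers of $X$ have trivial Albanese variety.
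\end{theorem}

Together with the splitting theorem of Fan and Zhang \cite{FZ}, this gives the weak Beauville--Bogomolov decomposition with a simply connected factor.

\begin{theorem}\label{thm:BB}
{\scshape Decomposition:} For $X$ as in Theorem \ref{thm:main} there are finite covers $V\times B\to X'\to X$ such that:
\begin{enumerate}
\item $X'\to X$ is \'etale, and $V\times B\to X'$ is a torsor under a finite group scheme,
\item $B$ is an abelian variety,
\item $V$ is a normal projective local complete intersection with $K_V\equiv0$ and $\pi_1(V)=1$.
\end{enumerate}
\end{theorem}

The inseparable cover and the singularities of $V$ are unavoidable, already in the weakly ordinary case \cite[\S1.2]{PZ26}. Both theorems apply to varieties that are far from ordinary, such as \'etale quotients of supersingular abelian varieties.

We also obtain a characterization of torus quotients with no hypothesis on rational curves. Recall that $\pi_1(X)$ is \emph{generically large} if the normalization of every positive-dimensional subvariety through a very general point has infinite image in it.

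\begin{corollary}\label{cor:large}
A smooth projective variety with $K_X\equiv0$ and generically large $\pi_1(X)$ is an \'etale quotient of an abelian variety.
\end{corollary}

\begin{remark}
We do not treat uniruled varieties with $K_X\equiv0$, for which the conjecture stays open. We also do not split $V$ further into Calabi--Yau and symplectic factors.
\end{remark}

\subsection{Strategy of the proof}
Let $f\colon X\dashrightarrow S$ be the Shafarevich map. The \'etale covers of $X$ come from covers $S_i$ of $S$, on which all subvarieties through a very general point acquire large degree. We deduce that a \emph{fixed} line bundle $M$ has $F^e_*M$ generically generated on $S_i$, for any $e$ and $i\gg0$ (Section \ref{sec:shaf}).

Non-uniruledness bounds the degree of $f^*F^e_*M$ from above. The two facts together force $f^*F^e_*\cO_S$ to be numerically flat. From this we construct a smooth model of $S$ with numerically flat cotangent bundle (Section \ref{sec:base}).

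It remains to show that such a variety $Y$ is covered by an abelian variety (Section \ref{sec:flat}). The finite quotients of Nori's fundamental group scheme of $Y$ have Lie algebras of dimension at most $\dim Y$. We use this, moduli of bundles and crystalline companions to make the identity component nilpotent modulo a subgroup of finite exponent. A weight argument then shows that the Albanese morphism of a suitable cover contracts no curve.

\subsection{Historical remarks}
If $X$ lifts projectively to characteristic zero, virtual abelianity follows by specialization. Liftings are known under ordinarity or height assumptions, combined with conditions on torsion or on $p$ \cite{BT,Tak}. Patakfalvi and Zdanowicz \cite{PZ26} split weakly ordinary varieties as $V\times B$ with $V$ of augmented irregularity zero, and proved virtual abelianity when $\dim V=2$. Whether a variety with numerically flat tangent bundle is covered by an abelian variety was asked in \cite{KW}. The $F$-split case is in \cite{EY}, building on \cite{MS87}. We need the general case as a step.

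Several ideas are borrowed. The Shafarevich map is due to Campana and Koll\'ar \cite{Ca,Ko}. Proposition \ref{prop:jets} adapts the differentiation argument of \cite{EKL}, with the Frobenius trace used as in \cite{MS14}. Lemma \ref{lem:uniform} is in the spirit of \cite{Ar}. The inequality in Lemma \ref{lem:flat} is an analogue of Barja's Clifford--Severi inequality \cite{Bar}. Lemma \ref{lem:cartier} is a Grothendieck--Lefschetz algebraization argument, and Lemma \ref{lem:nef} follows \cite{Ka}. Frobenius pullback on moduli spaces was used to study fundamental groups in \cite{EM}. Lemma \ref{lem:padic} is modelled on \cite{Ts,Kos}.

\section{General preliminaries}

\subsection{Notation and conventions}
We write $F$ for Frobenius and $q=p^e$. On a smooth projective variety of dimension $n$ we fix a very ample $H$. Degrees and slopes are taken against $H^{n-1}$. An open set is \emph{big} if its complement has codimension at least two. We often omit pullbacks from the notation.

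The letter $C$ denotes constants independent of the indices $e$ and $i$. For a fixed curve class $\gamma$, all effective $\QQ$-divisors $D$ satisfy $D\cdot\gamma\le C\deg D$. A pseudo-effective class of degree $\le0$ is numerically trivial.

\subsection{Numerically flat bundles}
A vector bundle is \emph{numerically flat} if it and its dual are nef. This can be tested after a proper surjective pullback. We use the following facts from \cite{La04,La11,MR}.
\begin{enumerate}[label=(N\arabic*)]
\item Numerically flat bundles form a Tannakian category that is closed under extensions. In particular, maps between them have constant rank. They are strongly semistable with numerically trivial Chern classes, and those of a given rank form a bounded family. Over $\overline{\FF}_p$ they are exactly the essentially finite bundles.
\item A strongly semistable torsion-free sheaf $E$ of degree $0$ has $\ch_2(E)H^{n-2}\le0$. If equality holds, and $E$ is reflexive or has the reduced Hilbert polynomial of $\cO$, then $E$ is numerically flat.
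\item If the cotangent bundle is semistable of degree $0$, then every semistable sheaf is strongly semistable.
\end{enumerate}

\subsection{Two estimates}

\begin{lemma}\label{lem:uniform}
Let $\mathcal F$ be a coherent sheaf on a smooth projective variety $X$. For $t\gg0$, every finite \'etale cover $g\colon X'\to X$ of degree $d$ satisfies $h^0(X',\mathcal F\otimes H^t)=d\,\chi(\mathcal F\otimes H^t)$. In particular $h^0(X',\mathcal F)\le Cd$.
\end{lemma}

\begin{proof}
Put $\mathcal A=g_*\cO_{X'}$, so $F^*\mathcal A\simeq\mathcal A$. Suppose $\mathcal A$ is $r$-regular. For a coherent $\mathcal G$, a resolution by sums of powers of $H$ shows that $H^{>0}(\mathcal G\otimes\mathcal A\otimes H^t)=0$ for $t\ge r+c(\mathcal G)$.

The trace $F_*F^!\mathcal E\to\mathcal E$ is surjective for each vector bundle $\mathcal E$. So $\cO_X$ has a left resolution by sheaves $F_*\mathcal G_j$ with $\mathcal G_j$ locally free. Tensoring it with $\mathcal A\otimes H^t$ gives $H^{>0}(\mathcal A\otimes H^t)=0$ whenever $pt\ge r+c$, with $c$ independent of $g$. Thus $\mathcal A$ is $(\lceil(r+c)/p\rceil+n)$-regular. Iterating bounds the regularity of $\mathcal A$ independently of $g$, and Riemann--Roch concludes the proof.
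\end{proof}

The next lemma is the only place where non-uniruledness enters.

\begin{lemma}\label{lem:MM}
Let $X$ be as in Theorem \ref{thm:main}, let $g\colon Y\to X$ be finite and purely inseparable with $Y$ normal, and let $D$ be a Weil divisor on $Y$. Then $\deg g_*\cO_Y(D)\le\deg g_*D$.
\end{lemma}

\begin{proof}
Riemann--Roch in codimension one gives $c_1(g_*\cO_Y(D))\equiv g_*(D-\frac12K_Y)$. As $Y$ is not uniruled, $K_Y\cdot(g^*H)^{n-1}\ge0$ by the Miyaoka--Mori theorem \cite{MM}.
\end{proof}

\section{The Shafarevich map and Frobenius}\label{sec:shaf}

In Sections \ref{sec:shaf} and \ref{sec:base} the field $k$ is uncountable. A point is \emph{very general} if it is generic over a countable field of definition.

\subsection{The tower of covers}

\begin{proposition}\label{prop:shaf}
Let $X$ be smooth and projective. After replacing $X$ by a finite \'etale cover, there are a dominant rational map $f\colon X\dashrightarrow S$ to a normal projective variety, a very ample $A$ on $S$, and a cofinal tower of Galois \'etale covers $X_i\to X$ with the following properties.
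\begin{enumerate}[label=(\alph*)]
\item The field $k(S)$ is algebraically closed in $k(X)$. Each prime divisor of $X$ dominates $S$ or a divisor of $S$. Hence $f$ is a morphism $X^\circ\to S^{\reg}$ on a big open set.
\item $X_i$ is birational to $X\times_SS_i$, for a Galois cover $S_i\to S$ that is \'etale over $S^{\reg}$.
\item Let $x\in S$ be very general and $v>0$. For $i\gg0$, each positive-dimensional subvariety of $S_i$ through a point over $x$ has $A$-degree greater than $v$.
\item No divisor of the normalized graph of $f$ that is exceptional over $X$ dominates $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We recall the construction of \cite{Ca,Ko}, to make clear that the characteristic plays no role. Call $Z\subseteq X$ \emph{small} if the fundamental group of its normalization has finite image in $\pi_1(X)$. This can be tested on any normal variety dominating $Z$.

Let $Z$ be small, of maximal dimension among those through a very general point. Let $y\in Z$ be generic over a field of definition of $Z$. If $Z'\ni y$ is small, spread out $(Z',y)$ to a family over a variety dominating $Z$. This family has small geometric generic fibre, and a section mapping to $Z$. So it sweeps out a small subvariety containing $Z$, and therefore $Z'\subseteq Z$. All very general points are conjugate. Hence each lies on a unique maximal small subvariety, and the Chow point of this subvariety defines $f$.

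Pass to a cover on which the geometric generic fibre of $f$ has trivial image in $\pi_1$. Then every \'etale cover of $X$ comes from a separable extension of $k(S)$. The valuation of a divisor of $X$ restricts to a trivial or divisorial valuation of $k(S)$. Extracting the finitely many that are missing from $S$ gives (a).

Choose a finite surjection $T\to S$ with $T$ normal, and a rational map $T\dashrightarrow X$ over $S$. The latter is defined in codimension one, so all $S_i$ become unramified over $T$ in codimension one. Hence the inertia subgroups of $\pi_1(X)$ at the divisors of $S$ are finite, and are trivial for all but finitely many divisors. Pass to an open normal subgroup meeting them trivially. Purity then gives (b).

Let $Z\subseteq S$ be positive-dimensional and contain $x$. The component of $f^{-1}(Z)$ dominating $Z$ is not small. So the degree over $Z$ of the components of its preimage in $S_i$ tends to infinity. This degree is a constructible function on the bounded family of those $Z$ with $A$-degree at most $v$. Since $k$ is uncountable, a single $i$ works for all of them. This proves (c).

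If (d) failed, a curve of the graph that is contracted in $X$ would map onto a curve through $x$. It would lift to every $S_i$, contradicting (c).
\end{proof}

By (d), a rational function on $X$ whose poles do not dominate $S$ lies in $k(S)$. Put $m=\dim S$ and $d_i=\deg(X_i/X)$, and assume $m>0$.

\subsection{Generic generation}

\begin{proposition}\label{prop:jets}
There is a power $M$ of $A$ with the following property. For every $e$, the sheaf $F^e_*M$ on $S_i$ is generically generated by global sections for $i\gg0$.
\end{proposition}

\begin{proof}
Fix a map $\omega_S\to A^c$ that is an isomorphism at $x$. It induces maps $\omega_{S_i}\to A^c$. Put $c_0=c+m+3$. Given an integer $T>m^2$, choose $i$ as in (c) with $v=T^m$, and a point $x_i\in S_i$ over $x$ with ideal $\fm$. Let $\mathbf B(b,t)$ be the base locus of $H^0(S_i,A^b\otimes\fm^t)$.

\emph{Claim.} If $m\le t\le T$ and $Z$ is a positive-dimensional component of $\mathbf B(b,t)$ through $x_i$, then $Z\not\subseteq\mathbf B(b+c_0,t-m)$.

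Let $(R,I)$ be the local ring at the generic point of $Z$. It is regular, of dimension $h=m-d$ where $d=\dim Z$. A basis $s_1,\dots,s_l$ of $H^0(A^b\otimes\fm^t)$ generates an $I$-primary ideal $\mathfrak a\subseteq I$. Choose sections $g_j$ of some $A^{b'}$ that give a composition series of $R/\mathfrak a$.

Order the products $s^\beta g_j$ with $|\beta|<q$ first by $|\beta|$, then by $\beta$, then by $j$. They define a filtration of $R/\mathfrak a^q$, and so of $R/I^q$, whose steps have length at most one. Exactly $\binom{q+h-1}{h}$ steps in $R/I^q$ are non-zero.

Multiply each of the corresponding products by a section not vanishing on $Z$, so that it has degree $(b+1)q$. Then multiply by sections of $A^q$ whose restrictions to $Z$ are linearly independent. The results are linearly independent modulo $I^q$. So for $e\gg0$ the map $H^0(A^{(b+2)q})\to R/I^q$ has rank at least
\[
(1+o(1))\,\frac{(A^d\cdot Z)\,q^m}{h!\,d!}>\operatorname{length}(\cO/\fm^{tq}).
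\]
Hence some $s\in H^0(A^{(b+2)q}\otimes\fm^{tq})$ is not in $I^q$.

For $e\gg0$ the sheaf $F^e_*\omega_{S_i}\otimes A^{m+1}$ is $0$-regular. So the sections
\[
\Tr^e(s\eta)\in H^0(\omega_{S_i}\otimes A^{b+m+3}),\qquad \eta\in H^0(\omega_{S_i}\otimes A^{(m+1)q}),
\]
generate $\mathfrak b\,\omega_{S_i}$ on the smooth locus, where $\mathfrak b$ is the smallest ideal with $s\in\mathfrak b^{[q]}$. We have $\mathfrak b\not\subseteq I$ because $s\notin I^{[q]}$. We have $\mathfrak b\subseteq\fm^{t-m}$ because $\fm^{tq}\subseteq(\fm^{t-m})^{[q]}$. The claim follows.

Start from $\mathbf B(0,T)=S_i$ and apply the claim $m$ times. The base loci decrease, and $x_i$ is isolated in $\mathbf B(mc_0,T-m^2)$. So the Seshadri constant of $A$ at $x_i$ is at least $(T-m^2)/mc_0$.

Now fix $e$ and choose $T$ so that this constant exceeds $mq+1$. For $q'=p^{e'}\gg0$ the sheaf $\omega_{S_i}\otimes A^{q'}$ separates $mqq'$-jets at $x_i$. So $F^{e+e'}_*(\omega_{S_i}\otimes A^{q'})$ is generated at $x_i$. Applying the trace, so is $F^e_*(\omega_{S_i}\otimes A)$. Take $M=A^{c+1}$.
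\end{proof}

We enlarge $M$ so that $\omega_S\otimes M\otimes A^{-1}$ has a non-zero section.

\section{The base of the Shafarevich map}\label{sec:base}

Let $X$ be as in Theorem \ref{thm:main}, of dimension $n\ge2$, and keep the notation of Section \ref{sec:shaf}. For a vector bundle on $S^{\reg}$, we let $f^*$ denote the reflexive extension to $X$ of its pullback to $X^\circ$. Put
\[
N=f^*M,\qquad V_e(D)=f^*F^e_*\cO_S(D),\qquad B_e=V_e(0),\qquad E_e=V_e(K_S)\simeq B_e^\vee\otimes E_0 .
\]
The sheaves $V_e(D)$ have rank $q^m$, and
\begin{equation}\label{eq:c1}
c_1(V_e(D))\equiv q^{m-1}f^*\big(D+\tfrac{q-1}{2}K_S\big).
\end{equation}

\subsection{Numerical flatness}

\begin{lemma}\label{lem:sep}
The map $f$ is separable and $f^*K_S\equiv0$. Moreover, $B_1$ is the normalization of $\cO_X$ in $k(X)\,k(S)^{1/p}$.
\end{lemma}

\begin{proof}
Let $g\colon Y_e\to X$ be the normalization in $k(X)\,k(S)^{1/q}$, of degree $r_e$. Put $Q_e=g_*\cO(\frac1qg^*N)$. The natural map $V_e(M)\to Q_e$ is generically surjective. So on some $X_i$ the sheaf $Q_e$ is generically generated by the $q^m$ elements of a generic basis of $F^e_*M$. Taking norms shows that $\det Q_e$ is $\QQ$-effective. By Lemma \ref{lem:MM} its degree is at most $Cr_e/q$.

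To prove separability we may assume $m<n$. Let $\Gamma$ be the generic complete intersection curve of large degree in the generic fibre of the normalized graph. It is a regular curve over a purely transcendental extension $\kappa$ of $k(S)$. We have $H^0(\cO_\Gamma)=\kappa$, and $k(\Gamma)$ is purely transcendental over $k(X)$.

Base change $\Gamma$ to $\kappa\,k(S_i)$. Our $q^m$ sections generate a coherent subsheaf $\mathcal G$, of rank $r_e$, in the generic stalk of $Q_e|_\Gamma$. This stalk is a field containing $\kappa\,k(S_i)^{1/q}$, so the sections stay linearly independent over the constants. Therefore
\[
q^m\le h^0(\mathcal G)\le r_e+\deg\mathcal G\le r_e+\det Q_e\cdot\Gamma\le r_e(1+C/q).
\]
As $q^m/r_e$ is a power of $p$, we get $r_e=q^m$ for $e\gg0$. So $f$ is separable.

Now $V_e(M)\subseteq Q_e$ has full rank. Hence $c_1(V_e(M))$ is $\QQ$-effective of degree at most $Cq^{m-1}$. Letting $e\to\infty$ in \eqref{eq:c1} gives $f^*K_S\equiv0$. Finally, $B_1\subseteq g_*\cO_{Y_1}$ are reflexive of the same rank, and $\deg B_1=0\ge\deg g_*\cO_{Y_1}$. So they are equal.
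\end{proof}

\begin{lemma}\label{lem:flat}
The sheaves $E_a$ and $B_a$ are numerically flat for all $a$.
\end{lemma}

\begin{proof}
Put $E=E_a$ and $\rho=p^{am}$. By \eqref{eq:c1}, $c_1(E)\equiv0$. Fix a general very ample divisor $D\subset S$ such that $D+K_S-2M$ is linearly equivalent to an effective divisor.

For $e>a$, choose $i$ so that $F^e_*M$ and $F^{e-a}_*M$ are generically generated on $S_i$. Take a generic isomorphism $\cO^{q^m/\rho}\to F^{e-a}_*M$, dualize it into $\omega_{S_i}$, and apply $F^a_*$. This gives an injection $F^e_*(\omega_{S_i}\otimes M^{-1})\to(F^a_*\omega_{S_i})^{q^m/\rho}$. So on $X_i$ we have injections of sheaves of rank $q^m$:
\begin{equation}\label{eq:zigzag}
\cO^{q^m}\longrightarrow V_e(M)\longleftarrow V_e(M-D)\longrightarrow E^{\,q^m/\rho}.
\end{equation}

\emph{Step 1: $E$ is strongly semistable.} Torsion-free quotients of $F^{b*}V_e(M)$ have degree $\ge0$. So those of $F^{b*}V_e(M-D)$ have degree at least $-Cp^bq^{m-1}d_i$. If $Q$ is a torsion-free quotient of $F^{b*}E$ on $X$, it follows that $(q^m/\rho)\deg Q\ge-Cp^bq^{m-1}$. Hence $\deg Q\ge0$.

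\emph{Step 2: counting sections.} Let $L=H^t$. We claim that a subspace of codimension at most $C_Lq^{m-1}d_i$ in $H^0(X_i,L)^{q^m}$ maps into $V_e(M-D)\otimes L$.

The divisor $D$ is normal, and $D\cap S^{\reg}$ is big in $D$. For $e\gg0$ the sheaf $F^e_*(\omega_D\otimes M^{-1})\otimes A^m$ is $0$-regular. By duality there are $q^{m-1}$ maps $F^e_*(M|_D)\to\omega_D\otimes A^m\subseteq A^{c'}|_D$ that together are generically injective. Here $c'$ does not depend on $e$.

As $f$ is separable and $D$ is general, the divisor $f^{-1}(D)\subset X^\circ$ is reduced. Let $Y$ be the normalized graph of $f^{-1}(D)\to D$, and put $Y_i=Y\times_XX_i$. Our $q^{m-1}$ maps send the sections of $F^e_*M$ on $S_i$ to sections of $A^{c'}$ on the normalized preimage of $D$, and hence on $Y_i$. We obtain a linear map
\[
H^0(X_i,L)^{q^m}\longrightarrow H^0(Y_i,L\otimes A^{c'})^{q^{m-1}} .
\]
Its kernel maps into $V_e(M-D)\otimes L$, as one checks at the generic points of $f^{-1}(D)$. Lemma \ref{lem:uniform}, applied to the pushforward of $L\otimes A^{c'}$ from $Y$, proves the claim.

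By \eqref{eq:zigzag} we now have
\[
(q^m/\rho)\,h^0(X_i,E\otimes L)\ge q^mh^0(X_i,L)-C_Lq^{m-1}d_i .
\]
Fix $t\gg0$, apply Lemma \ref{lem:uniform}, and let $e\to\infty$. We get $\chi(E\otimes H^t)\ge\rho\,\chi(H^t)$ for all $t\gg0$. Since $c_1(E)\equiv0$, this forces $\ch_2(E)H^{n-2}\ge0$. By (N2), $E$ is numerically flat, and then so is $B_a$.
\end{proof}

The algebra $F^{e*}B_e$ is augmented over $\cO_X$. By (N1), the powers of its augmentation ideal $\mathcal I$ are numerically flat subbundles. For $j<q$, the quotient $P^j$ by $\mathcal I^{j+1}$ extends the pullback of the sheaf of principal parts of order $j$ on $S^{\reg}$. The map $\operatorname{Sym}^j(\mathcal I/\mathcal I^2)\to\mathcal I^j/\mathcal I^{j+1}$ is an isomorphism on $X^\circ$, hence on $X$.

So at a point $z\in X$ with local ring $R$, we have $\varprojlim P^j\simeq R[[\tau_1,\dots,\tau_m]]$ and $F^{e*}B_e\simeq R[\tau]/(\tau_1^q,\dots,\tau_m^q)$. The inclusion $B_a\subseteq B_e$ is a relative Frobenius. It identifies $F^{e*}B_a$ with the subalgebra generated by the $\tau_j^{q/p^a}$.

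\begin{lemma}\label{lem:cartier}
The sheaf $F^{e*}V_e(M)$ is invertible over $F^{e*}B_e$. In particular $V_e(M)$ is locally free, and $F^{e*}V_e(M)\otimes N^{-1}$ is numerically flat.
\end{lemma}

\begin{proof}
Work at $z$, and put $U=\operatorname{Spec}R\cap X^\circ$ and $\Lambda=R[[\tau]]$. The pulled back principal parts $\mathcal N_j$ of $M$ are compatible invertible modules over $P^j|_U$. It suffices to show that they are compatibly trivial, because $F^{e*}V_e(M)=\mathcal N_j\otimes F^{e*}B_e$ on $U$ for $j\ge mq$.

Filter $J=\varprojlim H^0(U,\mathcal N_j)$ by the kernels of the projections. As $U$ is big, $\operatorname{gr}J$ is a homogeneous ideal of $R[\tau]$. So $J$ is a finite $\Lambda$-module and its filtration is $(\tau)$-stable. The jets of the sections of $M$ lie in $J$, so $\operatorname{gr}J$ is the unit ideal over $U$. Hence $(J/(\tau)^{j+1}J)|_U\simeq\mathcal N_j$ for all $j$.

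Thus $J$ is invertible at the points of $U\subset\operatorname{Spec}\Lambda$, and it agrees there with $J^{\vee\vee}$. The module $J^{\vee\vee}$ is free, since $\Lambda$ is a regular local ring. This proves invertibility. The $\mathcal I$-adic filtration gives the last assertion.
\end{proof}

\subsection{A smooth model}

\begin{lemma}\label{lem:nef}
For $z\in X$, $\varepsilon>0$ and $l\gg0$, some section of $N^l$ has multiplicity at most $\varepsilon l$ at $z$.
\end{lemma}

\begin{proof}
First, $N$ is nef. Indeed, take $0\ne s\in H^0(S,M)$ and a point $y$ on a curve $\Gamma\subset X$. The section of $V_e(M)$ given by $s$ maps to $f^*s\in F^e_*N$. So it does not vanish at $y$ once $q>\mult_yf^*s$. Then $N\cdot\Gamma\ge0$ by Lemma \ref{lem:cartier}.

By flattening and de Jong's theorem, there are alterations $X''\to X$ and $T\to S$, with $X''$ normal and $T$ smooth, such that $f$ induces an equidimensional morphism $X''\to T$ with connected fibres. By Proposition \ref{prop:shaf}(d), on $X''$ the divisor $N$ is the sum of $M$ and an effective vertical divisor.

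Apply Zariski's lemma over the codimension one points of $T$. Since $N$ is nef, it is the pullback of a $\QQ$-divisor $D\ge M$ on $T$. This divisor is nef and big. So there is a fixed effective $G$ such that $D-G/j$ is ample for all $j\gg0$.

The valuation $\mult_z$ has finitely many extensions to $k(X'')$. They vanish on a general member of a free linear system. Taking norms gives effective $\QQ$-divisors $\QQ$-linearly equivalent to $N$, with multiplicity $O(1/j)$ at $z$. Since $N$ is effective, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:model}
For $i\gg0$ there is a morphism $h\colon X_i\to Y$ onto a smooth projective variety with $\Omega_Y$ numerically flat. It satisfies $h_*\cO=\cO_Y$, has geometrically normal generic fibre, and induces $\pi_1(X_i)\simeq\pi_1(Y)$.
\end{proposition}

\begin{proof}
We first show that $E_a\otimes N$, for $a=0,1$, is globally generated on $X_i$ for $i\gg0$. The base loci descend to a decreasing sequence of closed subsets of $X$. So it suffices to treat one point $z\in X$.

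Put $\rho=p^{am}$. By Lemma \ref{lem:nef}, for $e\gg0$ there is a section $t$ of $E_0\otimes N^{q-2}$ with $\mult_zt\le q/2\rho$. By Proposition \ref{prop:shaf}(d), $t$ is the pullback of a rational section on $S$. So $\beta(u,u')=\Tr^{e-a}(tuu')$ defines a bilinear map
\[
\beta\colon V_e(M)\times V_e(M)\longrightarrow E_a\otimes N .
\]
A non-zero functional $\lambda$ on the fibre $E_a(z)$ is evaluation at some $0\ne b\in B_a(z)$. Then $\lambda\beta(u,u')=\langle bu,tu'\rangle$, where $\langle\,,\rangle$ is the perfect trace pairing between $V_e(M)$ and $V_e(K_S+(q-1)M)$. We have three estimates.
\begin{itemize}
\item The fibre $V_e(M)(z)\simeq B_e(z)$ is free of rank $q^m/\rho$ over $B_a(z)$. So multiplication by $b$ has rank at least $q^m/\rho$.
\item Multiplication by $t$ has determinant $t^{q^{m-1}}$. So its corank at $z$ is at most $q^m/2\rho$.
\item On some $X_i$ there is an injection $\cO^{q^m}\to V_e(M)$. The norm of its determinant has degree at most $Cq^{m-1}d_i$. So at some point $z_i$ over $z$ its corank is at most $Cq^{m-1}$.
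\end{itemize}
Therefore, on the span at $z_i$ of the global sections, $\lambda\beta$ has rank at least $q^m/2\rho-2Cq^{m-1}>0$. As $\lambda$ was arbitrary, $E_a\otimes N$ is generated at $z_i$.

Let $h\colon X_i\to Y$ be the Stein factorization of the resulting morphism to a product of two Grassmannians. All the sections come from $S_i$, by Proposition \ref{prop:shaf}(d). Those of $\omega_S\otimes M$ define a generically finite map on $S_i$. So $k(Y)=k(S_i)$.

The bundle $B_1=(E_1\otimes N)^\vee\otimes(E_0\otimes N)$ is the pullback of a vector bundle on $Y$, which must be $h_*B_1$. By Lemma \ref{lem:sep}, $h_*B_1=F_*\cO_Y$. Thus $F_*\cO_Y$ is locally free, and $Y$ is smooth by Kunz's theorem. Moreover $F_*\cO_Y$ is numerically flat. So is $\Omega_Y$, which is $\mathcal I/\mathcal I^2$ for the augmentation ideal $\mathcal I$ of $F^*F_*\cO_Y$. The generic fibre of $h$ is geometrically normal, because $X_i\times_YY^{1/p}=\operatorname{Spec}B_1$ is normal.

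Each divisor of $Y$ is dominated by a divisor of $X_i$, so it is also a divisor of $S_i$. Hence the covers $S_j\to S_i$ are unramified over $Y$ in codimension one. By purity they define \'etale covers of $Y$. This gives $\pi_1(X_i)\simeq\pi_1(Y)$.
\end{proof}

\section{Varieties with numerically flat cotangent bundle}\label{sec:flat}

\begin{proposition}\label{prop:flat}
Let $Y$ be a smooth projective variety with $\Omega_Y$ numerically flat. Then a finite \'etale cover of $Y$ is an abelian variety.
\end{proposition}

Put $n=\dim Y$. By Igusa's theorem, the invariant forms of $\Alb Y$ inject into $H^0(\Omega_Y)$. So by (N1) the Albanese morphism is smooth. Hence $\dim\Alb Y\le n$, and if equality holds then $Y$ is an abelian variety. It therefore suffices to find a finite \'etale cover with $b_1\ge2n$.

Semistability is open, so by (N2) and (N3) we can specialize $Y$ to a variety over $\overline{\FF}_p$ with the same property. \'Etale covers of the special fibre lift, with the same $b_1$. So \emph{in this section $k=\overline{\FF}_p$}. We also assume that $\dim\Alb Y$ is maximal among the finite \'etale covers of $Y$.

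For a line bundle $L$, the $\mathcal I$-adic filtration of $F^{e*}F^e_*L\otimes L^{-1}$ has truncated symmetric powers of $\Omega_Y$ as quotients. Hence $F^e_*\cO_Y$ and $\End(F^e_*L)$ are numerically flat, and $c_1(F^e_*L)/\operatorname{rk}\equiv L/q$.

\subsection{The fundamental group scheme}
Let $\Pi=\Pi(Y)$ be Nori's fundamental group scheme \cite{No}. By (N1), its representations are the numerically flat bundles. Subgroups are closed subgroup schemes, and \emph{open} means of finite index. A profinite group scheme $G$ over $k$ is the semidirect product $G^0\rtimes G_{\rm red}$.

Choose a field of definition $\FF_{q_0}$ for $Y$ and its base point. We enlarge it whenever necessary. Let $\phi$ denote the $q_0$-Frobenius endomorphism, both of $Y$ and of $\Pi$. A \emph{cover} of $Y$ is a finite \'etale morphism composed with a power of Frobenius. Every torsor under a finite group scheme is trivialized by a cover.

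The group $\Pi^{\ab}$ is an extension of the Tate module $\varprojlim\Alb Y[r]$ by a finite group scheme \cite{An}. So it is killed by $aP(\phi)$, where $a>0$ is an integer and $P\in\mathbb Z[t]$ is monic with roots of absolute value $q_0^{1/2}$.

\begin{lemma}\label{lem:lie}
Let $G$ be a finite quotient of a subgroup of $\Pi$. Then the Frobenius $G\to G^{(p)}$ has kernel of order at most $p^n$, and image of index at most $p^n$.
\end{lemma}

\begin{proof}
The two numbers are equal. The first can only decrease on passing to a subgroup, and the second on passing to a quotient. So we may assume that $G$ is a quotient of $\Pi$.

Let $Z\to Y$ be the corresponding torsor, trivialized by a cover $g$. The algebra map $\cO_Z\to g_*\cO$ is a map of numerically flat bundles. Its kernel corresponds to a $G$-stable proper ideal of $k[G]$, so it is zero. Thus $Z$ is integral. If $G_1$ is the Frobenius kernel, then $k(Z)^p\subseteq k(Z/G_1)$. Hence $|G_1|\le p^n$.
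\end{proof}

In particular, for each cover $Y'\to Y$ the image of $\Pi(Y')$ in $\Pi$ is open.

\subsection{Representations of bounded dimension}

\begin{lemma}\label{lem:jordan}
There is an open normal subgroup $U\subseteq\Pi$ on which all representations of $\Pi$ of dimension at most $n$ are triangularizable.
\end{lemma}

\begin{proof}
Let $k'\supseteq k$ be algebraically closed. Call a numerically flat bundle on $Y_{k'}$ \emph{absolutely stable} if it stays stable on every cover defined over $k$. Any numerically flat bundle acquires absolutely stable Jordan--H\"older factors on some cover. By boundedness and noetherian induction, it suffices to prove that absolutely stable bundles have rank one.

Suppose one has rank $r>1$. After a twist and a cover, we may assume its determinant is trivial. Let $\mathcal M$ be the projective moduli space \cite{La04} of semistable sheaves with trivial determinant and with the Hilbert polynomial of $\cO^r$. By (N2) and (N3) these are numerically flat. So $\phi^*$ defines a morphism $\mathsf V\colon\mathcal M\to\mathcal M$.

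Restriction to a smooth complete intersection curve $\Gamma$ of large degree is finite on $\mathcal M$, by the Lefschetz theorem of \cite[\S10]{La11}. So the theta bundle of $\Gamma$ pulls back to an ample class $\theta$ on $\mathcal M$. For a family over a complete curve $B$, the degree of $\theta$ is a fixed multiple of the discriminant on $\Gamma\times B$. Hence $\mathsf V^*\theta\equiv q_0\theta$, and $\mathsf V$ is finite.

Absolute stability is preserved by generization and by $\mathsf V$. Among the components of $\mathcal M$ with absolutely stable generic point, let $\mathcal M_0$ have maximal dimension $d$. Then each $\mathsf V^e(\mathcal M_0)$ is again a component. So the degree of $\mathsf V^e$ on $\mathcal M_0$ is at least $cq_0^{ed}$ for some $c>0$. We show that this degree is bounded.

Let $E$ be the geometric generic point of $\mathcal M_0$, and let $R$ be a local Artin $k'$-algebra. An $R$-point of the fibre of $\mathsf V^e$ through $E$ is a bundle $E'$ with $\phi^{e*}E'\simeq\phi^{e*}E_R$. The two descent data along $\phi^e$ differ by an element of
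\[
H^0(\End E\otimes\mathcal A)\otimes R,\qquad\text{where }\mathcal A=\phi^e_*\cO\otimes\phi^e_*\cO .
\]
The bundle $\mathcal A$ is trivialized by a cover, on which $E$ remains simple. So this element is a scalar, and it is a descent cocycle for a line bundle $\mathcal L$. Thus $E'\simeq E\otimes\mathcal L$ with $\mathcal L^r$ trivial. Taking for $R$ the local rings of the fibre shows that its length is at most the order of $\Pic_Y[r]$.

It follows that $d=0$. Then $E$ is defined over $k$, so it becomes trivial on a cover. This contradicts $r>1$.
\end{proof}

\subsection{$p$-adic representations}
We use two results on $F$-isocrystals on a smooth projective variety over a finite field.
\begin{enumerate}[label=(I\arabic*)]
\item If $\mu_{\max}(\Omega)\le0$, every convergent isocrystal has a locally free lattice whose reduction modulo $p$ is numerically flat. See \cite[Propositions 3.1, 4.1, 4.2]{ES} for the irreducible case; the general case follows by taking extensions.
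\item Consider an irreducible convergent $F$-isocrystal with $\overline\QQ_p$-coefficients and determinant of finite order. Its Frobenius polynomials have coefficients in one number field. Their roots are units at all places prime to $p$, and have all archimedean absolute values equal to $1$. Each Galois conjugate of this system of polynomials comes from another irreducible convergent $F$-isocrystal, called a companion \cite{Ab,AE,Ke1,Ke2}.
\end{enumerate}

\begin{lemma}\label{lem:padic}
Let $\sigma\colon\pi_1(Y)\to\GL_r(\QQ_p)$ be continuous. Suppose there is $g\in\GL_r(\QQ_p)$ with $\sigma\circ\phi=g\sigma g^{-1}$. Then $\sigma$ is unipotent on an open subgroup.
\end{lemma}

\begin{proof}
First, every convergent $F$-isocrystal on $Y$ has constant Newton polygon. Indeed, choose a lattice $\mathcal E$ as in (I1), and let $\Phi$ be the Frobenius structure. Let $a_{lj}$ be the largest integer with $\Phi^j(\bigwedge^l\mathcal E)\subseteq p^{a_{lj}}\bigwedge^l\mathcal E$. The reduction of $p^{-a_{lj}}\Phi^j$ is a non-zero map of numerically flat bundles, so it vanishes at no point. Hence at every point the sum of the $l$ smallest slopes is $\lim_ja_{lj}/j$. By the slope filtration, irreducible objects are isoclinic.

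Next take an irreducible $\overline\QQ_p$-representation of the arithmetic fundamental group of $Y$. The $\phi$-coinvariants of $\pi_1(Y)^{\ab}$ are finite. So after a constant twist its determinant has finite order. It corresponds to a unit-root $F$-isocrystal \cite{Cr}. All its companions are isoclinic, and thus of slope zero. By (I2) and Kronecker's theorem, the Frobenius eigenvalues are roots of unity of bounded order. By Chebotarev's theorem the image is finite.

Let $\mathfrak g$ be the Lie algebra of the compact group $\sigma(\pi_1(Y))$. As $g$ normalizes this group, it preserves a lattice in $\mathfrak g$. So the adjoint action on $\mathfrak g$ extends continuously to the arithmetic fundamental group. By the previous paragraph, $\mathfrak g$ is nilpotent.

After passing to an \'etale cover, the Zariski closure of the image of $\sigma$ is therefore the product of a torus and a unipotent group. A power of $g$ centralizes the torus. So the projection of $\sigma$ to the torus factors through the coinvariants of a power of $\phi$ on $\pi_1^{\ab}$. These are finite.
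\end{proof}

\subsection{Structure of the identity component}
We will use the following elementary identity.
\begin{equation}\label{eq:power}
\parbox{0.85\textwidth}{If $Z\subseteq G$ is central and $G/Z$ is commutative and killed by $p^a$, then $g\mapsto g^{p^{a+1}}$ is a homomorphism $G\to Z$.}
\end{equation}
Indeed, commutators in $G$ are killed by $p^a$, and $(gh)^s=g^sh^s[h,g]^{s(s-1)/2}$.

For a connected subquotient $Q$ of $\Pi$ put
\[
\delta(Q)=\log_p[Q^{(p)}:F(Q)]-\log_p|\ker F| .
\]
By Lemma \ref{lem:lie} we have $0\le\delta(Q)\le n$. By the snake lemma, $\delta$ is additive in exact sequences.

If $Q$ is commutative, its covariant Dieudonn\'e module is finitely generated over the noetherian twisted power series ring over $W(k)$ in the Frobenius of $Q$. So ascending chains of subgroups of $Q$ stabilize. In particular the order of $\ker F^e$ is bounded. It follows that $\delta(Q)=0$ only if $Q$ is finite.

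\begin{lemma}\label{lem:solv}
For $U$ as in Lemma \ref{lem:jordan}, the group $U^0$ is solvable.
\end{lemma}

\begin{proof}
Put $P=[U,U]^0$. Let $G$ be a finite quotient of $\Pi$. A chief factor of $G$ inside $G^0$ has height one, so its Lie algebra has dimension at most $n$. The group $[U,U]$ acts unipotently on this Lie algebra. The fixed vectors form a non-zero $G$-stable restricted subalgebra, which is then the whole algebra. So $P$ centralizes all these chief factors, and all finite quotients of $P$ are nilpotent.

Let $Q\subseteq P$ be a subgroup with $Q^{\ab}$ finite. We claim that $Q$ is finite. Write $\gamma_j$ for the lower central series. Some power $F^c$ maps $Q$ into $\gamma_2$, and so $F^{cj}$ maps $Q$ into $\gamma_{2^j}$. If $G$ is a finite quotient of $Q$ with $\gamma_{2^j}(G)\neq1$, then
\[
p^{2^j-1}\le[G:\gamma_{2^j}(G)]\le p^{ncj}.
\]
This fails for some $j$ independent of $G$. For that $j$, the map $F^{cj}$ kills every $G$, and so $|G|\le p^{ncj}$. This proves the claim.

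Thus $\delta$ drops strictly along the derived series of $P$, until we reach a finite nilpotent group. So $P$ is solvable. Since $U^0/P$ is commutative, so is $U^0$.
\end{proof}

Consider quotients of normal subgroups of $U$ contained in $U^0$. We call such a layer \emph{bounded} if it is commutative and killed by a power of $p$. We call it \emph{central} if $U$ acts trivially on it.

\begin{lemma}\label{lem:structure}
After shrinking $U$, there is a nilpotent quotient $\overline U$ of $U$, defined over $\FF_{q_0}$, with the following property. The kernel $T$ of $U^0\to\overline U$ has a finite filtration with bounded layers.
\end{lemma}

\begin{proof}
We first construct a finite filtration of $U^0$ whose layers are bounded or central. Let $Q$ be a layer of the derived series of $U^0$. For $a\gg0$, the group $Q'=p^aQ$ has no $p$-torsion, and $Q/Q'$ is bounded. Since $\delta(Q'/pQ')=0$, the group $Q'$ is the Tate module of a $p$-divisible group.

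The group $\pi=U_{\rm red}$ is the fundamental group of a finite \'etale cover of $Y$. It acts on $Q'$ compatibly with $\phi$. Apply Lemma \ref{lem:padic} to left multiplication on the finite-dimensional algebra $\End(Q')\otimes\QQ$. After shrinking $\pi$, it acts unipotently on each of the finitely many groups $Q'$.

Suppose $Q'\ne0$. Let $\lambda$ be the smallest valuation of an eigenvalue of $\phi$ on $Q'$, and let $Q'\to Q_\lambda$ be the corresponding isoclinic torsion-free quotient. For $l\lambda\in\mathbb Z$ put $\psi_l=p^{-l\lambda}\phi^l$. There is an integer $b$ such that all $p^b\psi_l$ are endomorphisms of $Q'$, and all $p^b\psi_l^{-1}$ are endomorphisms of $Q_\lambda$.

Let $u$ and $w$ be points of $U^0$ and $Q'$ with values in a $k$-algebra. From $\phi^l(uw)=\phi^l(u)\phi^l(w)$ and the absence of torsion we get
\[
p^b\psi_l(uw)=\phi^l(u)\cdot p^b\psi_l(w).
\]
For fixed $j$ and $l\gg0$, the group $\phi^l(U^0)$ acts trivially on $Q'/p^j$. So $p^{2b}(uw-w)$ vanishes in $Q_\lambda/p^j$ for every $j$. Hence $uw-w$ vanishes in $Q_\lambda$.

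As $\pi$ acts unipotently on $Q_\lambda$, the maximal torsion-free central quotient of $Q'$ is non-zero. Its kernel has smaller height, and induction gives the required filtration.

Next we reorder the layers. Suppose that a bounded layer lies directly above a central layer $Z$, and let $G$ be their extension. The map \eqref{eq:power} is a $U$-equivariant homomorphism $G\to Z$. Its image is a central layer, and its kernel is an extension of two bounded layers. So we can move the central layers to the top, one at a time, starting with the highest.

We obtain a normal subgroup $T$ with bounded layers such that $U^0/T$ has a finite filtration with central layers. Let $\pi'\subseteq\pi$ be the centralizer of $U^0/T$. By Kaloujnine's theorem on stability groups, $\pi/\pi'$ is nilpotent. So $\overline U=(U^0/T)\rtimes(\pi/\pi')$ is nilpotent. All these constructions are canonical, so they are defined over $\FF_{q_0}$.
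\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}
Suppose that $\dim\Alb Y<n$. Then there is a non-constant morphism from a smooth projective curve $\Gamma$ to a fibre of the Albanese morphism. We replace $\Gamma$ by covers freely, with compatible base points.

\emph{Step 1: the image of $\Pi(\Gamma)$ in $\overline U$ can be made trivial.}
Choose a cover $Y'\to Y$ such that $\Pi(Y')$ maps into $U$. Its image has finite index. So $U^{\ab}$ is killed by $aP(\phi)$, where $a>0$ and $P$ is monic with roots of absolute value $q_0^{1/2}$.

Lift $\Gamma$ to $Y'$. By maximality, $\Alb Y'\to\Alb Y$ is an isogeny, so $\Gamma$ is contracted in $\Alb Y'$. Hence $\Pi(\Gamma)$ has finite image in $\Pi(Y')^{\ab}$. After a cover, it maps into $\gamma_2(\overline U)$.

Suppose that $\Pi(\Gamma)$ maps into $\gamma_j(\overline U)$ with $j\ge2$. The layer $\gamma_j/\gamma_{j+1}$ is generated by the image of a $\phi$-equivariant multilinear map from $(U^{\ab})^j$. So it is killed by $a^jP_j(\phi)$, where $P_j$ has as its roots the $j$-fold products of roots of $P$. These have absolute value $q_0^{j/2}$.

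The image of $\Pi(\Gamma)^{\ab}$ in this layer is also killed by the Weil polynomial of $\Gamma$, which is coprime to $P_j$. So the image is killed by a positive integer. As a quotient of the Tate module of the Jacobian, it is then finite. After a cover, $\Pi(\Gamma)$ maps into $\gamma_{j+1}(\overline U)$. Since $\overline U$ is nilpotent, Step 1 follows.

From now on $\Gamma$ is fixed. The image $R\subseteq U$ of $\Pi(\Gamma)$ satisfies $R^0\subseteq T$. So $R^0$ has a filtration by normal subgroups of $R$ with $\ell$ commutative layers, all killed by some $p^b$.

\emph{Step 2: the contradiction.}
Put $W=F^e_*H$. The algebra $\End W$ is numerically flat. So the projective bundle of $W$ comes from a homomorphism $\Pi\to\mathrm{PGL}_r$ with finite image. Let $G$ be the image of $R$, and $\widetilde G\subseteq\GL_r$ its preimage. The structure group of $W|_\Gamma$ reduces to $\widetilde G$, which is a central extension of $G$ by $\Gm$.

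Apply \eqref{eq:power} to the preimage of the lowest layer of $G^0$, and divide $\widetilde G$ by the kernel of the resulting character. This removes the layer, and it acts on $\Gm$ by $z\mapsto z^{p^{b+1}}$. After $\ell$ such steps we reach a central extension of a finite constant group by $\Gm$. Its class has order prime to $p$, because $k^\times$ is uniquely $p$-divisible.

Hence $\widetilde G$ has a character $\chi$ that restricts to $z\mapsto z^w$ on $\Gm$, where $w$ has $p$-adic valuation $\ell(b+1)$. The character $\chi^r\det^{-w}$ factors through the finite group $G$. So $\chi$ defines a line bundle on $\Gamma$ of degree
\[
w\,\deg(W|_\Gamma)/r=w\,(H\cdot\Gamma)/p^e .
\]
Thus $p^e$ divides $p^{\ell(b+1)}(H\cdot\Gamma)$ for every $e$. This is absurd, since $H\cdot\Gamma>0$. \qed

\section{Varieties with numerically trivial canonical class}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
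Finite \'etale covers, Albanese varieties and uniruledness are insensitive to extension of the algebraically closed base field. So we may assume that $k$ is uncountable. The hypotheses also pass to finite \'etale covers, so we may apply Proposition \ref{prop:shaf}. If $S$ is a point, then $\pi_1(X)$ is finite and we are done. If $\dim X=1$, then $X$ is an elliptic curve.

Otherwise Proposition \ref{prop:model} gives $h\colon X_i\to Y$, and Proposition \ref{prop:flat} gives a finite \'etale cover $Y'\to Y$ by an abelian variety. Put $X'=X_i\times_YY'$. The morphism $X'\to Y'$ induces an isomorphism on fundamental groups. So the induced map $\Alb X'\to Y'$ is an isogeny. It has degree one, because $k(Y')$ is algebraically closed in $k(X')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BB}]
We use \cite[Theorem 1.1]{FZ}, in the following form. Let $X'$ be smooth and projective with $K_{X'}\equiv0$, and let $X'\to A$ be a surjective morphism to an abelian variety, with fibre $V$ over the origin. Then there is an isogeny $B\to A$ with $X'\times_AB\simeq V\times B$ over $B$.

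Apply this to the Albanese morphism of the cover $X'$ constructed above. That morphism is then flat, so $V$ is a local complete intersection with $K_V\equiv0$. By Proposition \ref{prop:model}, $V$ is connected and normal.

The isogeny is the composite of an \'etale morphism and a universal homeomorphism. Since $\pi_1(X')\simeq\pi_1(A)$, it follows that $\pi_1(V\times B)\to\pi_1(B)$ is an isomorphism. By the K\"unneth formula, $\pi_1(V)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:large}]
Rational curves have trivial image in $\pi_1(X)$, so $X$ is not uniruled. Take $X'$ as in the proof of Theorem \ref{thm:main}. The fibres of $X'\to\Alb X'$ have trivial image in $\pi_1(X')$, so this morphism is birational. Since $K_{X'}\equiv0$, it has no exceptional divisor. Hence it is an isomorphism.
\end{proof}

\end{document}
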